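\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\title[Compressible Navier--Stokes equations]{Compressible Navier--Stokes equations in three dimensions: prescribed energy and non-unique weak solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

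\begin{document}

\begin{abstract}
We study the barotropic compressible Navier--Stokes equations on the three-dimensional torus, with the full Newtonian viscous stress and an arbitrary smooth pressure law. We construct weak solutions with a prescribed energy profile. Their density is positive and H\"older continuous, their momentum is continuous in time with values in $L^2$, and their viscous stress is integrable. As a consequence, every smooth initial state without vacuum gives rise to infinitely many global weak solutions of bounded energy. This extends the non-uniqueness theorem of Buckmaster and Vicol to compressible fluids, for which earlier constructions required dissipation weaker than the Laplacian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Physical Motivation}
The compressible Navier--Stokes (NS) equations express the balance of mass and momentum in a viscous gas. Classical solutions are guaranteed only for short times or near equilibrium, so one is led to weak solutions. It is then natural to ask whether the two balance laws, together with finiteness of the energy, determine the motion.

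For incompressible fluids they do not, by a theorem of Buckmaster and Vicol \cite{BV19}. The proof makes essential use of the incompressible pressure, which adjusts itself to cancel any gradient. The pressure of a gas is tied to its density and cannot do this. We show that uniqueness nevertheless fails, even among flows whose density is almost constant.

\subsection{Model Equations and Previous Works}
Let $\T^3\triangleq\mathbb{R}^3/\mathbb{Z}^3$. The unknowns are the density $\rho>0$ and the momentum $m=\rho u$, and the equations are
\begin{equation}\label{CNS}
\partial_t\rho+\dv m=0,\qquad \partial_t m+\dv\cN(\rho,m)=0,
\end{equation}
where
\begin{align*}
\cN(\rho,m)&\triangleq\frac{m\otimes m}{\rho}+p(\rho)\Id-\bS\Big(\rho,\nabla\frac m\rho\Big),\\
\bS(\rho,\nabla u)&\triangleq\nu_1(\rho)\big(\nabla u+(\nabla u)^T\big)+\nu_2(\rho)(\dv u)\Id .
\end{align*}
Throughout, we assume
\begin{equation}\label{visc}
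p,\nu_1,\nu_2\in C^\infty((0,\infty)),\qquad \nu_1>0,\qquad 2\nu_1+3\nu_2\ge0 .
\end{equation}
The principal example has constant viscosities and $p(\rho)=\rho^\gamma$ with $\gamma\geq 1$. The total energy is
\[
\cE(\rho,m)\triangleq\int_{\T^3}\Big(\frac{|m|^2}{2\rho}+\rho\int_1^\rho\frac{p(\sigma)}{\sigma^2}\,d\sigma\Big)dx .
\]
We fix the exponent $r\triangleq\frac{1001}{1000}$.

\begin{define}\label{def weak}
A pair $(\rho,m)$ is a weak solution on $[0,T]$ if it satisfies \eqref{CNS} in the sense of distributions and
\[
0<\rho\in C^{\frac1{100}}([0,T]\times\T^3),\qquad m\in C([0,T];L^2),\qquad u=\frac m\rho\in L^r(0,T;W^{1,r}).
\]
It is a global weak solution if this holds for every $T>0$.
\end{define}

By the commutator lemma of DiPerna and Lions \cite{DL89}, such a density is a renormalized solution of the continuity equation.

We first recall the existence theory. Local classical solutions go back to Nash \cite{N62}, and global ones near equilibrium to Matsumura and Nishida \cite{MN80}. For constant viscosities and large data, Lions \cite{L98} obtained global weak solutions with $\nabla u\in L^2_{t,x}$ and an energy inequality when $\gamma\ge\frac95$. Feireisl, Novotn\'y, and Petzeltov\'a \cite{FNP01} extended this to $\gamma>\frac32$. These solutions enjoy weak--strong uniqueness \cite{FJN12}.

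Next, we turn to convex integration. For the compressible Euler equations, non-uniqueness of entropy solutions was established in \cite{DS10,CDK15}; see \cite{MQ26} for a recent Onsager-type theorem. For the incompressible NS equations, \cite{BV19} produced solutions in $C_tL^2_x$ with prescribed energy and integrable vorticity, and further results followed in \cite{BCV22,CL22}. The work closest to ours is that of Li, Qu, Zeng, and Zhang \cite{LQZZ22}. They proved non-uniqueness for compressible fluids when the Laplacian in the viscous term is weakened to $(-\Delta)^\alpha$ with $\alpha<1$. A counterpart for hypo-dissipative compressible magnetohydrodynamics was given by Li and Qu \cite{LQ26}. As far as we know, the physical case $\alpha=1$ has remained open.

The obstacle can be described as follows.
\begin{enumerate}
\item Oscillations of the momentum generate only nonnegative stresses. For an incompressible fluid, a stress error $E$ is made nonnegative by adding $|E|\Id$, and the pressure absorbs the resulting gradient. In \eqref{CNS}, only divergence-free stresses can be added at no cost.
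\item The choice $\|E\|_{L^\infty_x}\Id$ is divergence-free, but it is useful only when $E$ is small in $L^\infty_x$. To overcome the Laplacian, the perturbation has to concentrate in space, and then $E$ is small only in an integral norm.
\end{enumerate}

Our starting point is the strategy of Walker and Yamazaki \cite{WY24} for the stochastic surface quasi-geostrophic equations. They perturb a momentum variable, as in \cite{BSV19}, and they carry the gap between a prescribed profile and the current energy as an inductive quantity. Non-uniqueness then comes from the freedom in the profile. This way of prescribing energy descends from \cite{DS13,BMS21,HZZ23}. We combine it with a new perturbation whose stress error is nonnegative.

\subsection{Statement of Main Results}

\begin{define}
A subsolution on $[0,T]$ is a smooth triple $(\rho,m,R)$, with $\rho>0$ and $R$ symmetric and positive semidefinite, such that
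\[
\partial_t\rho+\dv m=0,\qquad\partial_tm+\dv\big(\cN(\rho,m)+R\big)=0 .
\]
\end{define}

\begin{theorem}\label{Theorem 1.1}
Assume \eqref{visc}. Let $(\bar\rho,\bar m,\bar R)$ be a subsolution on $[0,T]$ with $\bar R(0)=\bar R(T)=0$, and set
\[
\bar e\triangleq\cE(\bar\rho,\bar m)+\frac12\int_{\T^3}\Tr\bar R\,dx .
\]
Let $e\in C([0,T])$ satisfy $e>\bar e$ on $(0,T)$ and $e=\bar e$ on $\{0,T\}$. Then for every $\varepsilon>0$ there is a weak solution $(\rho,m)$ on $[0,T]$ that equals $(\bar\rho,\bar m)$ at $t=0$ and $t=T$, and satisfies
\begin{gather}
\cE(\rho,m)(t)=e(t)\qquad\text{for all }t\in[0,T],\label{energy}\\
\|\rho-\bar\rho\|_{C^{1/100}_{t,x}}+\|m-\bar m\|_{C_tL^1_x}\le\varepsilon .\label{close}
\end{gather}
\end{theorem}

Every classical solution is a subsolution with $\bar R=0$. For instance, a uniform gas at rest can start to move, follow any continuous energy profile above its initial level, and return to rest. Our second result concerns arbitrary data.

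\begin{theorem}\label{Theorem 1.2}
Assume \eqref{visc}, and let $(\rho^0,m^0)$ be smooth on $\T^3$ with $\rho^0>0$.
\begin{enumerate}
\item Let $T>0$, and let $(\rho^1,m^1)$ be smooth, with $\rho^1>0$ and with the same total mass and momentum as $(\rho^0,m^0)$. Then infinitely many weak solutions on $[0,T]$ start from $(\rho^0,m^0)$ and end at $(\rho^1,m^1)$.
\item Infinitely many global weak solutions of bounded energy start from $(\rho^0,m^0)$. If $m^0/\rho^0$ is not constant, then infinitely many of them have strictly decreasing energy on a common interval $[0,T_0]$ with $T_0>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Definition \ref{def weak} is the compressible counterpart of the class considered in \cite{BV19}. We claim neither $\nabla u\in L^2_{t,x}$ nor the energy inequality with viscous dissipation. Indeed, by weak--strong uniqueness, a solution with those properties cannot branch off a classical one. Uniqueness in the Lions--Feireisl class is not decided here.
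\end{remark}

\begin{remark}\label{idea}
The perturbation consists of thin travelling jets with temporal correctors, in the spirit of \cite{BV19,BCV22}. The jets sweep the torus along a long closed line, an idea we take from Bru\`e, Colombo, and Kumar \cite{BCK24}. They are added one direction at a time, as in Nash \cite{N54}.

The new part is the treatment of the sign. The viscous error of a jet is mainly a shear stress. It is therefore dominated by a large stress along the axis together with a much weaker stress across it. The axial stress travels with the jet and is balanced by a small wave of density and momentum. The transverse stress is carried outward by a convex Airy function to a disc much wider than the jet. There it is dilute enough to be balanced by the solution of a linear parabolic system. Both balances compress the gas slightly, and this takes the place of the incompressible pressure.
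\end{remark}

Section \ref{Section 2} fixes the parameters and states the tools. Sections \ref{Section 3} and \ref{Section 4} prove Theorems \ref{Theorem 1.1} and \ref{Theorem 1.2}. The auxiliary lemmas are proved in Section \ref{Appendix}.

\section{Preliminaries}\label{Section 2}
The construction depends on an integer $n\to\infty$. Constants implicit in $\lesssim$ are independent of $n$. In an identity between fields, $o(1)$ denotes a term that tends to zero uniformly on $[0,T]\times\T^3$; when it is a matrix, it is symmetric. We write $\langle f\rangle\triangleq\int_{\T^3}f\,dx$ and $\mathbb P_{\neq0}f\triangleq f-\langle f\rangle$. The operator $\Delta^{-1}$ is applied to $\mathbb P_{\neq0}f$ and returns a function of mean zero. Spatial derivatives are denoted by $\nabla$, and $\|\cdot\|_\infty$ is the supremum over space and time.

\subsection{Choice of Parameters}
We define the radius $s$, length $\ell$, amplitude $A$, and speed $c$ of a jet, and the radius $d$ of the surrounding disc, by
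\begin{equation}\label{param}
s\triangleq n^{-71},\qquad\ell\triangleq n^{-47},\qquad d\triangleq n^{-30},\qquad A\triangleq n^{93},\qquad c\triangleq n^{95}.
\end{equation}
No attempt is made to optimize the exponents. They satisfy
\begin{equation}\label{rel}
n^3s^2\ell A^2=1,\qquad \frac c\ell=s^{-2},\qquad\frac Ac=n^{-2},\qquad\frac{\ell d}{s}=n^{-6}.
\end{equation}

Fix a primitive vector $\zeta\in\mathbb Z^3$ and put $\hat\zeta\triangleq\zeta/|\zeta|$. Choose $U\in SL_3(\mathbb Z)$ with $U\be_3=\zeta$, and set
\[
Q\triangleq n^{29},\qquad k\triangleq U(1,Q,Q^2)^T,\qquad\be_z\triangleq k/|k| .
\]
Then $\be_z\to\hat\zeta$ as $n\to\infty$. We use orthonormal coordinates $(y,z)\in\mathbb R^2\times\mathbb R$ in which $z=x\cdot\be_z$. The subscripts $z$ and $\perp$ denote components along and across $\be_z$. For a function $g$ supported in the cylinder $Z\triangleq\{|y|\le d,\ |z|\le3\ell\}$, define the travelling wave
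\[
[g](t,x)\triangleq\sum_{j\in n^{-1}\mathbb Z^3}g(x-j-ct\be_z).
\]
The summands have disjoint supports. The function $[g]$ is $n^{-1}\mathbb Z^3$-periodic in $x$ and satisfies $(\partial_t+c\partial_z)[g]=0$.

\begin{lemma}\label{sweep}
For large $n$, every such $[g]$ is periodic in time with period $T_n\triangleq|k|/(nc)\gtrsim n^{-38}$, and
\[
\sup_x\int_0^{T_n}|[g](t,x)|\,dt\lesssim s^2\|g\|_{L^\infty}.
\]
\end{lemma}

\subsection{Operators and Negligible Forces}

\begin{define}
A sequence of smooth vector fields $F_n$ on $[0,T]\times\T^3$ is negligible if there are smooth symmetric matrix fields $K_n\ge0$ such that
\[
\mathbb P_{\ne0}F_n+\dv K_n=0,\qquad\|K_n\|_{C_tL^1_x}\to0 .
\]
\end{define}

A finite sum of negligible sequences is negligible.

\begin{lemma}\label{negl}
The following sequences of smooth fields are negligible:
\begin{enumerate}
\item $F_n$, if $\|F_n\|_{C_tL^1_x}\to0$;
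\item $\dv E_n$, if $E_n$ is symmetric and $\|E_n\|_\infty\to0$;
\item $\beta_nF_n$, if the scalars $\beta_n$ are bounded in $C_tC^1_x$, and $F_n$ is $n^{-1}\mathbb Z^3$-periodic with $\langle F_n\rangle=0$ and $n^{-1}\|F_n\|_{C_tL^1_x}\to0$.
\end{enumerate}
\end{lemma}

Given a smooth $\rho>0$ on $[0,T]\times\T^3$, let $\cL Y\triangleq\dv\bS(\rho,\nabla(Y/\rho))$.

\begin{lemma}\label{parab}
Let $X$ be either $L^r((0,T)\times\T^3)$ or the parabolic H\"older space $C^{\alpha/2,\alpha}_{t,x}$ with $\alpha=10^{-3}$. For smooth $F$ and $G$, the problem
\[
\partial_tY-\cL Y=F+\dv G,\qquad Y(0)=0,
\]
has a unique smooth solution, and
\begin{equation}\label{par1}
\|Y\|_X+\|\nabla Y\|_X\lesssim\|F\|_X+\|G\|_X .
\end{equation}
If $G=0$, then also
\begin{equation}\label{par2}
\|\partial_tY\|_X+\|\nabla^2Y\|_X\lesssim\|F\|_X .
\end{equation}
\end{lemma}

\section{Proof of Theorem \ref{Theorem 1.1}}\label{Section 3}

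\subsection{Setup}
We may assume $\varepsilon<\frac12\min\bar\rho$. Put
\[
\delta_q\triangleq4^{-q}\max_{[0,T]}\big(e-\cE(\bar\rho,\bar m)\big),\qquad q\ge0 .
\]
We measure the small part of each increment by the distance
\[
\mathfrak d\big((\rho',m'),(\rho,m)\big)\triangleq\|\rho'-\rho\|_{C^{1/100}_{t,x}}+\|m'-m\|_{C_tL^1_x}+\Big\|\nabla\Big(\frac{m'}{\rho'}-\frac m\rho\Big)\Big\|_{L^r_{t,x}} .
\]

\subsection{Inductive Hypothesis}
At level $q$ we ask for a subsolution $(\rho_q,m_q,R_q)$ that coincides with $(\bar\rho,\bar m,\bar R)$ near $t=0$ and near $t=T$, and satisfies
\begin{equation}\label{ind}
\frac12\langle\Tr R_q\rangle<e-\cE(\rho_q,m_q)\le\delta_q\qquad\text{on }(0,T).
\end{equation}
Since $R_q\ge0$, the energy gap in \eqref{ind} also controls $\|R_q\|_{C_tL^1_x}$.

\subsection{Base Step $q=0$}
The triple $(\bar\rho,\bar m,\bar R)$ satisfies \eqref{ind} with $q=0$, by the assumption $e>\bar e$ and the definition of $\delta_0$.

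\subsection{Main Iteration: Step $q\to q+1$}

\begin{proposition}\label{iter}
If $(\rho_q,m_q,R_q)$ satisfies the inductive hypothesis at level $q$, then there is a subsolution satisfying it at level $q+1$ such that
\begin{subequations}\label{cauchy}
\begin{align}
\mathfrak d\big((\rho_{q+1},m_{q+1}),(\rho_q,m_q)\big)&\le2^{-q-1}\varepsilon,\label{cauchy a}\\
\|m_{q+1}-m_q\|_{C_tL^2_x}^2&\le3\|\rho_q\|_\infty\delta_q .\label{cauchy b}
\end{align}
\end{subequations}
\end{proposition}

This will follow from finitely many applications of the next statement. It trades a rank-one stress for a small nonnegative one.

\begin{proposition}\label{step}
Let $\rho>0$, $m$, and $a$ be smooth on $[0,T]\times\T^3$, where $a$ is a scalar that vanishes near $t=0$ and near $t=T$. Let $\zeta\in\mathbb Z^3$ be primitive. Then for all large $n$ there are smooth fields $\varrho$, $\mu$, and $K=K^T\ge0$, supported in a compact time interval of $(0,T)$ that does not depend on $n$, such that
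\begin{subequations}
\begin{align}
&\partial_t\varrho+\dv\mu=0,\label{step a}\\
&\partial_t\mu+\dv\big(\cN(\rho+\varrho,m+\mu)-\cN(\rho,m)-a^2\hat\zeta\otimes\hat\zeta+K\big)=0 .\label{step b}
\end{align}
\end{subequations}
Moreover, as $n\to\infty$,
\begin{subequations}
\begin{align}
&\|K\|_{C_tL^1_x}\to0,\label{step c}\\
&\mathfrak d\big((\rho+\varrho,m+\mu),(\rho,m)\big)\to0,\label{step d}\\
&\langle|\mu|^2\rangle=\langle\rho a^2\rangle+o(1),\quad\cE(\rho+\varrho,m+\mu)=\cE(\rho,m)+\tfrac12\langle a^2\rangle+o(1).\label{step e}
\end{align}
\end{subequations}
\end{proposition}

The proof of Proposition \ref{step} occupies Sections \ref{constr}--\ref{control}. In these sections, constants may depend on $\rho$, $m$, $a$, and $\zeta$. We fix $\chi\in C_c^\infty((0,T);[0,1])$ equal to one on the time support of $a$.

\subsubsection{Construction of the Perturbation}\label{constr}

\emph{The jets.} Choose $\psi_0\in C_c^\infty(B(0,1))$ with $\int_{\mathbb R^3}(\partial_1\partial_3\psi_0)^2=1$. Choose $\theta_0\in C_c^\infty(B(0,2);[0,1])$ equal to one on $B(0,1)$. Define
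\[
\psi\triangleq As\ell\Big[\psi_0\Big(\frac ys,\frac z\ell\Big)\Big],\qquad w\triangleq\partial_{y_1}\partial_z\psi,\qquad\Theta\triangleq\Big[\theta_0^5\Big(\frac ys,\frac z\ell\Big)\Big],
\]
and let $\Omega=\Omega(t)\triangleq\supp\Theta(t)$. By \eqref{rel},
\begin{equation}\label{norm}
\langle w^2\rangle=1,\qquad|\Omega|\lesssim A^{-2}.
\end{equation}
With $b\triangleq a\sqrt\rho$, set
\begin{equation}\label{one}
\begin{gathered}
\Psi\triangleq\frac{b\psi}{c}(\be_{y_1}\otimes\be_z+\be_z\otimes\be_{y_1}),\\
\varrho_1\triangleq\dv\dv\Psi,\qquad\mu_1\triangleq-\partial_t\dv\Psi .
\end{gathered}
\end{equation}

\emph{The axial correctors.} Let
\[
f_1\triangleq w^2,\qquad f_2\triangleq n^{-1}A^2\Theta,\qquad\alpha_1\triangleq a^2,\qquad\alpha_2\triangleq\chi .
\]
The term $\alpha_1f_1$ is the stress produced by the jets, and $\alpha_2f_2$ is the axial stress of Remark \ref{idea}. Define
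\[
\Xi\triangleq\sum_{i=1}^2\alpha_i\mathbb P_{\ne0}f_i,\qquad g\triangleq(c^{-1}\partial_t+\partial_z)\Xi=\sum_{i=1}^2\beta_i\mathbb P_{\ne0}f_i,
\]
where the functions $\beta_i\triangleq(c^{-1}\partial_t+\partial_z)\alpha_i$ are bounded in every $C^j$. Set
\begin{equation}\label{two}
\varrho_2\triangleq c^{-2}\mathbb P_{\ne0}\Xi,\qquad\mu_2\triangleq c^{-1}(\mathbb P_{\ne0}\Xi)\be_z,\qquad\mu_3\triangleq-c^{-1}\nabla\Delta^{-1}g .
\end{equation}
Direct differentiation gives
\begin{equation}\label{two eq}
\partial_t\varrho_2+\dv(\mu_2+\mu_3)=0,\qquad\partial_t\mu_2+\dv(\Xi\,\be_z\otimes\be_z)=(\mathbb P_{\ne0}g)\be_z .
\end{equation}

\emph{The transverse stress.} Let $h(y)\triangleq s(s^2+|y|^2)^{1/2}$. The matrix $\cof\nabla_y^2h$ has the eigenvalues $s(s^2+|y|^2)^{-1/2}$ and $s^3(s^2+|y|^2)^{-3/2}$. Like the cofactor matrix of any Hessian, it is divergence-free (see \cite{S18} for such positive tensors). We regard it as a $3\times3$ matrix that annihilates $\be_z$.

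Let $\omega(y)=\omega_0(y/d)$ and $\eta(z)=\eta_0(z/\ell)$ be cutoffs with values in $[0,1]$. We take $\omega=1$ for $|y|\le d/2$ and $\eta=1$ for $|z|\le2\ell$, with $\omega\eta$ supported in $Z$. Define
\[
K^\perp\triangleq n^2s^{-2}\big[\eta\,\omega\cof\nabla_y^2h\big],\qquad P\triangleq K^\perp-n^2s^{-2}\big[\eta\cof\nabla_y^2(\omega h)\big].
\]
Then $\dv K^\perp=\dv P$. For every $v\in\mathbb R^3$,
\begin{equation}\label{Kperp}
v\cdot K^\perp v\gtrsim n^2s^{-2}1_\Omega|v_\perp|^2,\qquad\|K^\perp\|_{C_tL^1_x}\lesssim n^3\cdot n^2s^{-2}\cdot\ell sd=n^{-1}.
\end{equation}
The profile of $P$ vanishes for $|y|\le d/2$. For $d/2\le|y|\le d$ we have $|\nabla^i_yh|\lesssim sd^{1-i}$. Since $n^2/(sd)=n^{103}$, it follows that
\begin{equation}\label{P}
|\nabla_y^i\partial_z^jP|\lesssim n^{103}d^{-i}\ell^{-j},\qquad|\supp P(t)|\lesssim n^3d^2\ell=n^{-104}.
\end{equation}

\emph{The transverse corrector.} Let
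\[
\bar P(x)\triangleq\frac1{T_n}\int_0^{T_n}P(t,x)\,dt,\qquad\Pi(t,x)\triangleq\int_0^t\big(P(t',x)-\bar P(x)\big)dt' .
\]
Let $Y$ solve $\partial_tY-\cL Y=-\dv\Pi$ with $Y(0)=0$, and set
\begin{equation}\label{four}
\varrho_4\triangleq-\dv(\chi Y),\qquad\mu_4\triangleq\partial_t(\chi Y).
\end{equation}

Finally, we define
\[
\varrho\triangleq\varrho_1+\varrho_2+\varrho_4,\qquad\mu\triangleq\mu_1+\mu_2+\mu_3+\mu_4 .
\]
These fields vanish for $t\notin\supp\chi$, and $\langle\mu\rangle=0$. Equation \eqref{step a} follows from \eqref{one}, \eqref{two eq}, and \eqref{four}.

\subsubsection{Perturbative Estimates}
We separate the parts that are supported in $\Omega$:
\[
\varrho^{\inn}\triangleq\varrho_1+c^{-2}\sum_i\alpha_if_i,\qquad\mu^{\inn}\triangleq\mu_1+c^{-1}\sum_i\alpha_if_i\,\be_z .
\]
The outer parts are then defined by
\[
\varrho=\varrho^{\inn}+\varrho^{\out},\qquad\mu=\mu^{\inn}+\mu^{\out}+\mu_3 .
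\]

\begin{proposition}\label{inner}
The inner parts satisfy
\begin{gather}
|\varrho^{\inn}|\lesssim\chi n^{-2}\Theta,\qquad|\mu_z^{\inn}|\lesssim\chi A\Theta,\qquad|\mu^{\inn}_\perp|\lesssim\chi s^{-1}\Theta,\label{in1}\\
|\mu^{\inn}-bw\be_z|\lesssim\chi n^{-2}A\Theta,\qquad|\partial_t^2\Psi|\lesssim\chi As^{-1}\Theta,\qquad|\nabla^2\varrho^{\inn}|\lesssim s^{-2}1_\Omega .\label{in2}
\end{gather}
The first derivatives in $y$, $z$, and $t$ of the quantities in \eqref{in1} obey the same bounds with $\Theta$ replaced by $s^{-1}\Theta^{4/5}$, $\ell^{-1}\Theta^{4/5}$, and $s^{-2}\Theta^{4/5}$, respectively.
\end{proposition}

\begin{proof}
A derivative of $\psi$ or $\Theta$ in $y$, $z$, or $t$ costs $s^{-1}$, $\ell^{-1}$, or $c/\ell=s^{-2}$, respectively. Also $|\nabla\theta_0^5|\lesssim\theta_0^4$, and $\chi\Theta=1$ on the support of $b\psi$. From \eqref{one} and \eqref{rel},
\begin{align*}
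\varrho_1&=2c^{-1}\partial_{y_1}\partial_z(b\psi)=O(A/c),\\
(\mu_1)_z&=-c^{-1}\partial_t\partial_{y_1}(b\psi)=bw+O(As),\\
(\mu_1)_\perp&=-c^{-1}\partial_t\partial_z(b\psi)\be_{y_1}=O(A/(cs)),
\end{align*}
and $|\partial_t^2\Psi|\lesssim c^{-1}As\ell s^{-4}=A/s$. The remaining terms are controlled by $|\alpha_if_i|\lesssim\chi A^2\Theta$ and $A/c=n^{-2}$.
\end{proof}

\begin{proposition}\label{outer}
The outer parts satisfy $\|\nabla\mu^{\out}\|_{L^r_{t,x}}\to0$ and
\begin{equation}\label{out1}
\begin{gathered}
\|\varrho^{\out}\|_\infty\lesssim n^{-39+\frac15},\qquad\|\nabla\varrho^{\out}\|_\infty+\|\mu^{\out}\|_\infty\lesssim n^{-9+\frac15},\\
\|\partial_t\varrho^{\out}\|_\infty+\|\nabla^2\varrho^{\out}\|_\infty+\|\nabla\mu^{\out}\|_\infty\lesssim n^{38+\frac15}.
\end{gathered}
\end{equation}
Moreover, $\partial_t\mu_4-\cL\mu_4+\dv(\chi K^\perp)$ is negligible.
\end{proposition}

\begin{proof}
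Lemma \ref{sweep} and \eqref{P} give
\begin{equation}\label{Pi}
|\bar P|\lesssim n^{-1},\qquad|\nabla_y^i\partial_z^j\Pi|\lesssim n^{-39}d^{-i}\ell^{-j}.
\end{equation}
The matrix $\Pi$ has only transverse entries, so $\dv\Pi$ involves only $\nabla_y$. Hence $\Pi$, $\dv\Pi$, and $\nabla\dv\Pi$ are bounded by constant multiples of $n^{-39}$, $n^{-9}$, and $n^{38}$. One further derivative in space or time costs at most $s^{-2}=n^{142}$. Passing to the H\"older norm of Lemma \ref{parab} therefore costs at most $n^{142\alpha}\le n^{1/5}$.

We apply \eqref{par1} to $Y$, then \eqref{par2} to $Y$, and then \eqref{par2} to $\partial_jY$. The equation for $\partial_jY$ has the force $-\partial_j\dv\Pi+[\partial_j,\cL]Y$, and the commutator has order two. In the H\"older norm, we obtain
\begin{equation}\label{Y}
\begin{gathered}
\|Y\|+\|\nabla Y\|\lesssim n^{-39+\frac15},\qquad\|\partial_tY\|+\|\nabla^2Y\|\lesssim n^{-9+\frac15},\\
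\|\nabla\partial_tY\|+\|\nabla^3Y\|\lesssim n^{38+\frac15}.
\end{gathered}
\end{equation}
The differences $\varrho^{\out}-\varrho_4$ and $\mu^{\out}-\mu_4$ involve only $\alpha_i\langle f_i\rangle$ and $\langle\Xi\rangle$. They are $O(c^{-1})$ together with their spatial derivatives. The time derivative of the first is also $O(c^{-1})$, because $\partial_t\langle\Xi\rangle=c\langle g\rangle=O(c)$. This proves \eqref{out1}.

Next, differentiate in time the identity
\[
(\partial_t-\cL)(\chi Y)=-\dv(\chi\Pi)+\chi'Y .
\]
The derivative of the coefficients of $\cL$ produces the divergence of a symmetric matrix that is linear in $\chi Y$ and $\nabla(\chi Y)$. By \eqref{Pi} and \eqref{Y},
\[
\partial_t\mu_4-\cL\mu_4=-\dv(\chi P)+\dv o(1)+o(1).
\]
Since $\dv P=\dv K^\perp$, the last claim follows from Lemma \ref{negl}. By \eqref{P}, we also have $\|P\|_{L^r_{t,x}}\lesssim n^{103-104/r}\to0$. Thus \eqref{par1} gives $\|\nabla\mu_4\|_{L^r_{t,x}}\to0$.
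\end{proof}

\begin{proposition}\label{third}
We have
\begin{equation}\label{mu3}
\|\mu_3\|_\infty\lesssim\frac{A^2s}{c},\qquad\|\mu_3\|_{C_tW^{1,r}_x}\lesssim\frac{n^{1/5}}{c},\qquad\|\nabla^2\mu_3\|_{C_tL^r_x}\lesssim\frac{n^{1/5}}{cs}.
\end{equation}
Moreover, $(\mathbb P_{\ne0}g)\be_z+\partial_t\mu_3$ is negligible.
\end{proposition}

\begin{proof}
By \eqref{norm}, $\|f_i\|_{L^r}\lesssim A^{2/1001}\le n^{1/5}$ and $\|\nabla f_i\|_{L^r}\lesssim n^{1/5}/s$. The last two bounds in \eqref{mu3} follow from the Calder\'on--Zygmund inequality.

For the first bound, the kernel of $\nabla\Delta^{-1}$ is $O(|x|^{-2})$, and $|g|\lesssim1+A^2 1_\Omega$. The integral of $|x|^{-2}$ over any infinite cylinder of radius $2s$ is $O(s)$. So the jet nearest to a given point contributes $O(A^2s)$. The other jets lie at distance $\gtrsim1/n$ and together contribute $O(n^2)$, which is smaller.

The field $(\mathbb P_{\ne0}g)\be_z$ is negligible by Lemma \ref{negl} (3). Next,
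\[
\partial_t\mu_3=\sum_{i=1}^2\Big(\nabla\partial_z\Delta^{-1}(\beta_i\mathbb P_{\ne0}f_i)-\nabla\Delta^{-1}(\tilde\beta_i\mathbb P_{\ne0}f_i)\Big),\qquad\tilde\beta_i\triangleq(c^{-1}\partial_t+\partial_z)\beta_i .
\]
The function $v_i\triangleq\Delta^{-1}f_i$ is $n^{-1}\mathbb Z^3$-periodic. By scaling, $\|\nabla^jv_i\|_{L^r}\lesssim n^{j-2+\frac15}$ for $j=0,1,2$. For $\beta\in\{\beta_i,\tilde\beta_i\}$ we write
\[
\beta\,\mathbb P_{\ne0}f_i=\Delta(\beta v_i)-2\nabla\beta\cdot\nabla v_i-v_i\Delta\beta .
\]
The last two terms are $O(n^{-4/5})$ in $C_tL^r_x$. It follows that
\[
\Big\|\partial_t\mu_3-\sum_i\beta_i\nabla\partial_zv_i\Big\|_{C_tL^r_x}\lesssim n^{-4/5}.
\]
Parts (1) and (3) of Lemma \ref{negl} complete the proof.
\end{proof}

\subsubsection{Stress Decomposition Estimates}
We add the pieces of the perturbation in three stages:
\begin{gather*}
\tilde\rho\triangleq\rho+\varrho^{\out},\qquad\tilde m\triangleq m+\mu^{\out},\\
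\rho'\triangleq\tilde\rho+\varrho^{\inn},\qquad m^*\triangleq\tilde m+\mu^{\inn},\qquad m'\triangleq m^*+\mu_3 .
\end{gather*}
For large $n$, the densities $\tilde\rho$ and $\rho'$ lie in a fixed compact subset of $(0,\infty)$. By \eqref{out1},
\begin{equation}\label{tilde}
|\tilde m|+|\nabla\tilde\rho|\lesssim1,\qquad|\nabla\tilde m|+|\nabla^2\tilde\rho|\lesssim n^{39}.
\end{equation}
Also by \eqref{out1}, $|\varrho^{\out}|\,|\nabla\mu^{\out}|\lesssim n^{-3/5}$. Hence the first stage is linear up to a uniformly small error:
\begin{equation}\label{stage1}
\cN(\tilde\rho,\tilde m)-\cN(\rho,m)=-\bS\big(\rho,\nabla(\mu_4/\rho)\big)+o(1).
\end{equation}
The other two stages define symmetric matrices $E$ and $D$ through
\begin{align}
\cN(\rho',m^*)-\cN(\tilde\rho,\tilde m)&=a^2w^2\,\be_z\otimes\be_z+\partial_t^2\Psi+E,\label{stage2}\\
\cN(\rho',m')-\cN(\rho',m^*)&=D .\label{stage3}
\end{align}

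The error $E$ is where the sign matters.

\begin{proposition}\label{sign}
For large $n$, the matrix
\[
K^*\triangleq\chi\big(f_2\,\be_z\otimes\be_z+K^\perp+n^{-1}\Id\big)-E
\]
is positive semidefinite, and $\|K^*\|_{C_tL^1_x}\to0$.
\end{proposition}

\begin{proof}
We claim that
\begin{equation}\label{E}
\begin{gathered}
|E_{\perp\perp}|\lesssim\chi s^{-2}\Theta^{4/5},\qquad|E_{z\perp}|\lesssim\chi As^{-1}\Theta^{4/5},\\
|E_{zz}|\lesssim\chi\big(n^{-2}A^2\Theta+s^{-2}\Theta^{4/5}\big).
\end{gathered}
\end{equation}
We check each contribution to \eqref{stage2}, using Proposition \ref{inner} and \eqref{tilde}.

The matrix $\partial_t^2\Psi$ has only $z\perp$ entries, and they are bounded in \eqref{in2}. The pressure contributes $O(\chi\Theta)$.

In $m^*\otimes m^*/\rho'-\tilde m\otimes\tilde m/\tilde\rho$, the $\perp\perp$ entries are $O(\chi s^{-2}\Theta)$ and the $z\perp$ entries are $O(\chi As^{-1}\Theta)$. Since $|\rho'-\rho|\lesssim n^{-2}$ and $b^2=a^2\rho$, the $zz$ entry equals $a^2w^2+O(\chi n^{-2}A^2\Theta)$.

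For the viscous term, consider the velocity increment
\[
V\triangleq\frac{m^*}{\rho'}-\frac{\tilde m}{\tilde\rho}=\frac{\mu^{\inn}}{\rho'}-\frac{\tilde m\varrho^{\inn}}{\rho'\tilde\rho}.
\]
Because $A/\ell=n^{140}\le s^{-2}$, it satisfies
\begin{equation}\label{V}
|\nabla_yV_z|\lesssim\chi As^{-1}\Theta^{4/5},\qquad|\partial_zV_z|+|\nabla V_\perp|\lesssim\chi s^{-2}\Theta^{4/5}.
\end{equation}
The large derivative $\nabla_yV_z$ enters only the $z\perp$ entries of $\bS(\rho',\nabla V)$. The change in the viscosity coefficients contributes $O(|\varrho^{\inn}|\,|\nabla(\tilde m/\tilde\rho)|)=O(\chi n^{39}\Theta)$. This proves \eqref{E}.

By considering separately the cases $\Theta^{1/5}\ge n^{-42}$ and $\Theta^{1/5}<n^{-42}$, we find
\[
s^{-2}\Theta^{4/5}\le n^{-2}A^2\Theta+n^{-26}.
\]
Also $\Theta^{4/5}\le\Theta^{1/2}1_\Omega$, so Young's inequality gives
\[
2As^{-1}\Theta^{4/5}|v_z||v_\perp|\le n^{-3/2}A^2\Theta\,v_z^2+n^{3/2}s^{-2}1_\Omega|v_\perp|^2 .
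\]
Thus, for every $v\in\mathbb R^3$,
\[
|v\cdot Ev|\lesssim\chi\big(n^{-3/2}A^2\Theta\,v_z^2+n^{3/2}s^{-2}1_\Omega|v_\perp|^2+n^{-26}|v|^2\big).
\]
Since $f_2=n^{-1}A^2\Theta$, the first bound in \eqref{Kperp} shows that $K^*\ge0$ for large $n$. Finally, \eqref{norm}, \eqref{Kperp}, and \eqref{E} give $\|K^*\|_{C_tL^1_x}\lesssim n^{-1}$.
\end{proof}

\begin{proposition}\label{D}
The field $\dv D$ is negligible.
\end{proposition}

\begin{proof}
We have
\[
D=\frac{m^*\otimes\mu_3+\mu_3\otimes m^*+\mu_3\otimes\mu_3}{\rho'}-\bS\Big(\rho',\nabla\frac{\mu_3}{\rho'}\Big).
\]
Proposition \ref{inner}, \eqref{mu3}, and \eqref{tilde} give
\begin{gather*}
|m^*|+|\mu_3|\lesssim A,\qquad|\nabla m^*|\lesssim As^{-1}1_\Omega+n^{39},\\
|\nabla\rho'|\lesssim s^{-1}1_\Omega+1,\qquad|\nabla^2\rho'|\lesssim s^{-2}1_\Omega+n^{39}.
\end{gather*}
Since $n^{39}\le s^{-1}\le A$, it follows that
\[
|\nabla D|\lesssim|\nabla^2\mu_3|+A\big(|\nabla\mu_3|+|\mu_3|\big)+As^{-1}1_\Omega|\mu_3| .
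\]
By \eqref{norm} and \eqref{mu3},
\[
\|\nabla D\|_{C_tL^1_x}\lesssim\frac{n^{1/5}}{cs}+\frac{n^{1/5}A}{c}+\frac Ac\to0 .
\]
Lemma \ref{negl} (1) now applies.
\end{proof}

We can now prove \eqref{step b} and \eqref{step c}. Let
\[
F\triangleq\partial_t\mu+\dv\big(\cN(\rho',m')-\cN(\rho,m)-a^2\hat\zeta\otimes\hat\zeta\big).
\]
By \eqref{one}, $\partial_t\mu_1+\dv\partial_t^2\Psi=0$. Since $\langle f_1\rangle=1$, $\langle f_2\rangle\lesssim n^{-1}$, and $\be_z\to\hat\zeta$, we also have
\[
(a^2w^2+\chi f_2)\,\be_z\otimes\be_z-a^2\hat\zeta\otimes\hat\zeta=\Xi\,\be_z\otimes\be_z+o(1).
\]
Adding \eqref{stage1}, \eqref{stage2}, and \eqref{stage3}, and using \eqref{two eq}, we obtain
\begin{align*}
F+\dv K^*={}&\big((\mathbb P_{\ne0}g)\be_z+\partial_t\mu_3\big)+\big(\partial_t\mu_4-\cL\mu_4+\dv(\chi K^\perp)\big)\\
&+\dv D+\dv o(1).
\end{align*}
The right side is negligible by Propositions \ref{outer}, \ref{third}, and \ref{D} and by Lemma \ref{negl} (2). It has mean zero, because $\langle\mu\rangle=0$. Hence there is $K^{**}\ge0$ such that
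\[
F+\dv(K^*+K^{**})=0,\qquad\|K^{**}\|_{C_tL^1_x}\to0 .
\]
The field $F$ vanishes for $t\notin\supp\chi$. Choose $\tilde\chi\in C_c^\infty((0,T);[0,1])$ equal to one on $\supp\chi$. Then $K\triangleq\tilde\chi(K^*+K^{**})$ satisfies \eqref{step b} and \eqref{step c}.

\subsubsection{Control of the Energy}\label{control}
By Propositions \ref{inner}--\ref{third} and \eqref{norm},
\[
\|\mu-bw\be_z\|_{C_tL^2_x}\to0,\qquad\|bw\|_{C_tL^1_x}\lesssim A^{-1}.
\]
For the term $\mu_3$ we used
\[
\|\mu_3\|_{L^2}^2\le\|\mu_3\|_\infty\|\mu_3\|_{L^1}\lesssim n^{-74}.
\]
The function $w^2$ is $n^{-1}\mathbb Z^3$-periodic with mean one. Therefore $\langle\varphi w^2\rangle=\langle\varphi\rangle+O(1/n)$ uniformly in time, for every fixed smooth $\varphi$. Taking $\varphi=\rho a^2$ and $\varphi=a^2$ gives \eqref{step e}, since $\varrho\to0$ uniformly and $\mu\to0$ in $C_tL^1_x$.

It remains to verify \eqref{step d}. We have $\|\varrho\|_\infty\lesssim n^{-2}$ and $\|\varrho\|_{C^1_{t,x}}\lesssim n^{140}$. By interpolation,
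\[
\|\varrho\|_{C^{1/100}_{t,x}}\lesssim n^{-2+1.42}\to0 .
\]
For the velocity, write
\[
\frac{m'}{\rho'}-\frac m\rho=\Big(\frac{\tilde m}{\tilde\rho}-\frac m\rho\Big)+V+\frac{\mu_3}{\rho'} .
\]
The gradient of the first term tends to zero in $L^r_{t,x}$ by Proposition \ref{outer}. By \eqref{V} and \eqref{mu3},
\[
\|\nabla V\|_{C_tL^r_x}\lesssim n^{164-186/r}\to0,\qquad\Big\|\nabla\frac{\mu_3}{\rho'}\Big\|_{C_tL^r_x}\lesssim\frac{n^{1/5}}{cs}\to0 .
\]
This completes the proof of Proposition \ref{step}.

\subsubsection{Proof of Proposition \ref{iter}}
Let
\[
G\triangleq e-\cE(\rho_q,m_q),\qquad G_0\triangleq G-\tfrac12\langle\Tr R_q\rangle .
\]
Both functions are continuous on $[0,T]$, positive on $(0,T)$, and zero at the endpoints. Choose a compact interval $I\subset(0,T)$ outside which $G\le\delta_{q+1}/2$. Choose $\phi\in C_c^\infty((0,T);[0,1])$ equal to one on $I$. Then choose $0\le\kappa\in C_c^\infty((0,T))$ such that
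\[
\kappa>0\text{ on }\supp\phi,\qquad\tfrac32\kappa<G_0\text{ on }(0,T),\qquad G_0-\tfrac32\kappa\le\tfrac12\delta_{q+1}\text{ on }I .
\]
With $\tilde R\triangleq R_q+\kappa\Id$, the triple $(\rho_q,m_q,\tilde R)$ is again a subsolution. The matrix $\tilde R$ is positive definite on the compact set $\supp\phi\times\T^3$. By Lemma \ref{nash}, there are primitive vectors $\zeta_1,\dots,\zeta_J$ and smooth functions $a_j$, supported in $\supp\phi\times\T^3$, such that
\[
\phi^2\tilde R=\sum_{j=1}^Ja_j^2\,\hat\zeta_j\otimes\hat\zeta_j .
\]

We apply Proposition \ref{step} with $(a_1,\zeta_1),\dots,(a_J,\zeta_J)$ in turn. Each application starts from the output of the previous one, and its parameter $n$ is chosen after all the earlier ones. We obtain a subsolution $(\rho_{q+1},m_{q+1},R_{q+1})$ with
\[
R_{q+1}\triangleq(1-\phi^2)\tilde R+\sum_{j=1}^JK_j\ge0 .
\]
It coincides with $(\rho_q,m_q,\tilde R)$ outside a compact interval $I'\subset(0,T)$ that does not depend on the parameters $n$.

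In what follows, $o(1)$ denotes a quantity that can be made as small as we like, uniformly in time, by the successive choice of these parameters. By \eqref{step c} and \eqref{step e},
\begin{align*}
e-\cE(\rho_{q+1},m_{q+1})&=G-\tfrac12\phi^2\langle\Tr\tilde R\rangle+o(1),\\
e-\cE(\rho_{q+1},m_{q+1})-\tfrac12\langle\Tr R_{q+1}\rangle&=G_0-\tfrac32\kappa+o(1).
\end{align*}
The first line is at most $\frac12\delta_{q+1}+o(1)$, both on $I$ and off $I$. In the second line, $G_0-\frac32\kappa$ has a positive minimum on $I'$, and the error vanishes off $I'$. Thus \eqref{ind} holds at level $q+1$.

Estimate \eqref{cauchy a} follows from \eqref{step d}. The increments of momentum are almost orthogonal in $L^2_x$, because each one is arbitrarily small in $C_tL^1_x$ once its predecessors have been fixed. Hence \eqref{step e} gives
\[
\langle|m_{q+1}-m_q|^2\rangle=\phi^2\langle\rho_q\Tr\tilde R\rangle+o(1)\le2\|\rho_q\|_\infty\delta_q+o(1).
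\]
This yields \eqref{cauchy b}. \qed

\begin{proof}[Proof of Theorem \ref{Theorem 1.1}]
By \eqref{cauchy a}, we have $|\rho_q-\bar\rho|\le\varepsilon$ for all $q$. So the densities remain in a fixed compact subset of $(0,\infty)$. By \eqref{cauchy}, $\rho_q$ converges in $C^{1/100}_{t,x}$, $m_q$ converges in $C_tL^2_x$, and $m_q/\rho_q$ converges in $L^r_tW^{1,r}_x$. Call the limit $(\rho,m)$.

Then $\cN(\rho_q,m_q)\to\cN(\rho,m)$ in $L^1_{t,x}$, and $R_q\to0$ in $C_tL^1_x$ by \eqref{ind}. Hence $(\rho,m)$ is a weak solution, and it has the required values at $t=0$ and $t=T$. Finally, \eqref{ind} gives \eqref{energy}, and summing \eqref{cauchy a} gives \eqref{close}.
\end{proof}

\section{Proof of Theorem \ref{Theorem 1.2}}\label{Section 4}

\subsection{Subsolutions with Given End States}
Differentiating \eqref{CNS} formally in time determines the first three time derivatives of $(\rho,m)$ at $t=0$ in terms of $(\rho^0,m^0)$. In the same way, it determines those at $t=T$ in terms of $(\rho^1,m^1)$. All of these derivatives have mean zero.

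Choose smooth fields $\bar\rho>0$ and $m^\sharp$ that have these values and derivatives at the endpoints, and whose means are constant in time. To do so, interpolate between the two states by convex combinations that are constant near the endpoints. Then add the Taylor terms, multiplied by cutoffs of sufficiently short support.

Write $\tau\triangleq t(T-t)$. The function $\partial_t\bar\rho+\dv m^\sharp$ has mean zero and is $O(\tau^3)$. Therefore
\[
\bar m\triangleq m^\sharp-\nabla\Delta^{-1}\big(\partial_t\bar\rho+\dv m^\sharp\big)
\]
satisfies the continuity equation, and it has the same endpoint derivatives as $m^\sharp$ up to order two. Consequently, the residual
\[
\bar F\triangleq\partial_t\bar m+\dv\cN(\bar\rho,\bar m)
\]
has mean zero and is $O(\tau^2)$, together with its spatial derivatives.

Let $v$ be the mean-zero solution of the elliptic system $\dv(\nabla v+(\nabla v)^T)=\bar F$. For a large enough constant $C$,
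\[
\bar R\triangleq C\tau^2\Id-\nabla v-(\nabla v)^T\ge0 .
\]
Thus $(\bar\rho,\bar m,\bar R)$ is a subsolution that joins the two states, and $\bar R=O(\tau^2)$.

\subsection{Non-uniqueness}

\begin{proof}[Proof of Theorem \ref{Theorem 1.2}]
(1) Apply Theorem \ref{Theorem 1.1} to the subsolution just constructed, with $e_\lambda\triangleq\bar e+\lambda\tau$ for $\lambda>0$. Different values of $\lambda$ give different energies, and hence different solutions.

(2) Take $T=1$, and let $(\rho^1,m^1)$ be the constant state $(\langle\rho^0\rangle,\langle m^0\rangle)$. This state is a stationary solution, so we can use it to continue the solutions from (1) for $t\ge1$. They are continuous in time, so the extensions are global weak solutions. Their energy is bounded.

Now suppose that $u^0\triangleq m^0/\rho^0$ is not constant. Since $\bar F(0)=0$ and $\bar R=O(t^2)$, the classical energy identity at $t=0$ gives
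\[
\bar e'(0)=-\int_{\T^3}\bS(\rho^0,\nabla u^0):\nabla u^0\,dx .
\]
By \eqref{visc}, the integrand dominates a positive multiple of the squared trace-free part of $\nabla u^0+(\nabla u^0)^T$. On $\T^3$, that part vanishes identically only when $u^0$ is constant. Hence $\bar e'(0)<0$. There is therefore $T_0>0$ such that $e_\lambda'<0$ on $[0,T_0]$ for all $0<\lambda<\frac12|\bar e'(0)|$. The corresponding solutions already differ on $[0,T_0]$.
\end{proof}

\section{Appendix}\label{Appendix}

\subsection{Further Preliminaries}
The following decomposition is due to Nash \cite{N54}. See \cite{DS17} for this form.

\begin{lemma}\label{nash}
Let $\mathcal K$ be a compact set of positive definite symmetric $3\times3$ matrices. There are finitely many primitive vectors $\zeta_j\in\mathbb Z^3$ and smooth functions $\Gamma_j$, defined near $\mathcal K$, such that
\[
R=\sum_j\Gamma_j(R)^2\,\hat\zeta_j\otimes\hat\zeta_j\qquad\text{for all }R\in\mathcal K .
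\]
\end{lemma}

We also need to write a force as the divergence of a nonnegative stress. Mechanically, this amounts to building a truss in which every member is in compression.

\begin{lemma}\label{truss}
Let $F$ be a smooth vector field on $[0,T]\times\T^3$ that is $N^{-1}\mathbb Z^3$-periodic for some $N\in\mathbb N$, and let $\epsilon>0$. There is a smooth symmetric $K\ge0$ with
\[
\dv K=\mathbb P_{\ne0}F,\qquad\|K\|_{C_tL^1_x}\le CN^{-1}\|F\|_{C_tL^1_x}+\epsilon,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
By scaling, we may take $N=1$. In this proof, $\delta$ is the Dirac mass on $\T$. Let $\sigma$ be the periodic function equal to $\frac12-x$ on $(0,1)$, so that $\sigma'=\delta-1$. Consider the matrix-valued measures
\begin{align*}
S_1\triangleq{}&\sigma(x_1)\delta(x_2)\delta(x_3)\,\be_1\otimes\be_1+\sigma(x_2)\delta(x_3)(\be_1\otimes\be_2+\be_2\otimes\be_1)\\
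&+\sigma(x_3)(\be_1\otimes\be_3+\be_3\otimes\be_1),\\
M_1\triangleq{}&\delta(x_2)\delta(x_3)\,\be_1\otimes\be_1+\delta(x_3)(\be_1\otimes\be_1+\be_2\otimes\be_2)+\Id .
\end{align*}
They satisfy
\[
\dv S_1=\big(\delta(x_1)\delta(x_2)\delta(x_3)-1\big)\be_1,\qquad\dv M_1=0,\qquad M_1\pm S_1\ge0 .
\]
Define $S_i$ and $M_i$ for $i=2,3$ by permuting the coordinates. For small $\epsilon'>0$, the matrix
\[
K\triangleq\sum_{i=1}^3\Big(S_i*F_i+M_i*\sqrt{F_i^2+\epsilon'}\Big)
\]
has the required properties.
\end{proof}

\subsection{Proofs of Lemmas \ref{sweep}, \ref{negl}, and \ref{parab}}

\begin{proof}[Proof of Lemma \ref{sweep}]
In time $T_n$ the wave moves by the lattice vector $k/n$, so it is periodic. Also $T_n\gtrsim Q^2/(nc)=n^{-38}$.

The lattice $n^{-1}\mathbb Z^3$ has the basis
\[
n^{-1}k,\qquad n^{-1}U(0,1,Q)^T,\qquad n^{-1}U(0,0,1)^T .
\]
Let $\pi$ be the orthogonal projection onto $k^\perp$. Since $nQ=1/d$, the projected lattice $\Lambda\triangleq\pi(n^{-1}\mathbb Z^3)$ is generated by
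\[
d\,\pi U\be_1\qquad\text{and}\qquad d\,\pi U(\be_2+Q^{-1}\be_1).
\]
As $n\to\infty$, the vectors $\pi U\be_1$ and $\pi U\be_2$ converge to a basis of $\zeta^\perp$. Hence a disc of radius $d$ contains $O(1)$ points of $\Lambda$.

Summing over the multiples of $k/n$ unfolds the time integral into an integral over $z\in\mathbb R$. With $y=\pi x$, we get
\[
\int_0^{T_n}|[g](t,x)|\,dt\le\frac1c\sum_{y'\in\Lambda}\int_{\mathbb R}|g(y-y',z)|\,dz\lesssim\frac\ell c\|g\|_{L^\infty}=s^2\|g\|_{L^\infty}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{negl}]
Part (1) is Lemma \ref{truss} with $N=1$, applied to $-F_n$. For part (2), take $K_n=\|E_n\|_\infty\Id-E_n$.

For part (3), Lemma \ref{truss} with $N=n$ gives $K_n^\pm\ge0$ such that $\dv K_n^\pm=\mp F_n$ and $\|K_n^\pm\|_{C_tL^1_x}\to0$. Let $C_0\ge\sup_n\|\beta_n\|_\infty$. Then
\[
\beta_nF_n+\dv\big((\beta_n+C_0)K_n^++C_0K_n^-\big)=K_n^+\nabla\beta_n .
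\]
The matrix under the divergence is nonnegative and tends to zero in $C_tL^1_x$. The right side is negligible by part (1).
\end{proof}

\begin{proof}[Proof of Lemma \ref{parab}]
The principal symbol of $-\cL$ has the eigenvalues $\nu_1|\xi|^2/\rho$ and $(2\nu_1+\nu_2)|\xi|^2/\rho$. By \eqref{visc}, both are bounded below by a positive multiple of $|\xi|^2$. Thus $\partial_t-\cL$ is a uniformly parabolic system in the sense of Petrovskii, with smooth coefficients.

For such a system on $\T^3$, the problem with force $F$ and zero initial data is uniquely solvable, and the solution is smooth when $F$ is. The Schauder and $L^r$ estimates bound $Y$, $\nabla Y$, $\nabla^2Y$, and $\partial_tY$ in $X$ by $C\|F\|_X$; see \cite{S65} and \cite[Chapter VII]{LSU68}. This proves the lemma when $G=0$.

In general, let $Y^j$ be the solution with force $G\be_j$, for $j=1,2,3$. Then $Y-\sum_j\partial_jY^j$ is the solution with force
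\[
F-\sum_j[\partial_j,\cL]Y^j .
\]
The commutators have order two, so the norm of this force in $X$ is $\lesssim\|F\|_X+\|G\|_X$. Estimate \eqref{par1} follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCK24} E. Bru\`e, M. Colombo, and A. Kumar, \emph{Flexibility of two-dimensional Euler flows with integrable vorticity}, arXiv:2408.07934.

\bibitem{BCV22} T. Buckmaster, M. Colombo, and V. Vicol, \emph{Wild solutions of the Navier--Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1}, J. Eur. Math. Soc. \textbf{24} (2022), 3333--3378.

\bibitem{BSV19} T. Buckmaster, S. Shkoller, and V. Vicol, \emph{Nonuniqueness of weak solutions to the SQG equation}, Comm. Pure Appl. Math. \textbf{72} (2019), 1809--1874.

\bibitem{BV19} T. Buckmaster and V. Vicol, \emph{Nonuniqueness of weak solutions to the Navier--Stokes equation}, Ann. of Math. \textbf{189} (2019), 101--144.

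\bibitem{BMS21} J. Burczak, S. Modena, and L. Sz\'ekelyhidi Jr., \emph{Non uniqueness of power-law flows}, Comm. Math. Phys. \textbf{388} (2021), 199--243.

\bibitem{CL22} A. Cheskidov and X. Luo, \emph{Sharp nonuniqueness for the Navier--Stokes equations}, Invent. Math. \textbf{229} (2022), 987--1054.

\bibitem{CDK15} E. Chiodaroli, C. De Lellis, and O. Kreml, \emph{Global ill-posedness of the isentropic system of gas dynamics}, Comm. Pure Appl. Math. \textbf{68} (2015), 1157--1190.

\bibitem{DS17} S. Daneri and L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{224} (2017), 471--514.

\bibitem{DS10} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{195} (2010), 225--260.

\bibitem{DS13} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{Dissipative continuous Euler flows}, Invent. Math. \textbf{193} (2013), 377--407.

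\bibitem{DL89} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989), 511--547.

\bibitem{FJN12} E. Feireisl, B. J. Jin, and A. Novotn\'y, \emph{Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier--Stokes system}, J. Math. Fluid Mech. \textbf{14} (2012), 717--730.

\bibitem{FNP01} E. Feireisl, A. Novotn\'y, and H. Petzeltov\'a, \emph{On the existence of globally defined weak solutions to the Navier--Stokes equations}, J. Math. Fluid Mech. \textbf{3} (2001), 358--392.

\bibitem{HZZ23} M. Hofmanov\'a, R. Zhu, and X. Zhu, \emph{Global-in-time probabilistically strong and Markov solutions to stochastic 3D Navier--Stokes equations: existence and nonuniqueness}, Ann. Probab. \textbf{51} (2023), 524--579.

\bibitem{LSU68} O. A. Ladyzhenskaya, V. A. Solonnikov, and N. N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

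\bibitem{LQ26} H. Li and P. Qu, \emph{Non-uniqueness for the hypo-dissipative compressible 3D magnetohydrodynamic equations}, arXiv:2606.21040.

\bibitem{LQZZ22} Y. Li, P. Qu, Z. Zeng, and D. Zhang, \emph{Non-uniqueness for the hypo-viscous compressible Navier--Stokes equations}, arXiv preprint, 2022.

\bibitem{L98} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models}, Oxford Univ. Press, 1998.

\bibitem{MQ26} S. Mao and P. Qu, \emph{An Onsager-type theorem for the compressible Euler equations}, arXiv:2610.41499.

\bibitem{MN80} A. Matsumura and T. Nishida, \emph{The initial value problem for the equations of motion of viscous and heat-conductive gases}, J. Math. Kyoto Univ. \textbf{20} (1980), 67--104.

\bibitem{N54} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

\bibitem{N62} J. Nash, \emph{Le probl\`eme de Cauchy pour les \'equations diff\'erentielles d'un fluide g\'en\'eral}, Bull. Soc. Math. France \textbf{90} (1962), 487--497.

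\bibitem{S18} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

\bibitem{S65} V. A. Solonnikov, \emph{On boundary value problems for linear parabolic systems of differential equations of general form}, Trudy Mat. Inst. Steklov. \textbf{83} (1965), 3--163.

\bibitem{WY24} E. Walker and K. Yamazaki, \emph{Surface quasi-geostrophic equations forced by random noise: prescribed energy and non-unique Markov selections}, arXiv preprint, July 2024.

\end{thebibliography}

\end{document}
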